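\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Nn}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\BB}{\mathbf B}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title{Extrapolation and linear extension of Sobolev functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

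\begin{document}

\begin{abstract}
We show that for every $E\subset\R^n$ and every $p$, $\max(1,n/2)<p<\infty$, functions on $E$ can be extended to the Sobolev space $L^{2,p}(\R^n)$ by a linear operator whose norm depends only on $n$ and $p$. We prove the same for $L^{1,p}(\R^n)$, $1<p<\infty$. This settles, in orders one and two, the linear extension problem in the range $p\le n$. The proof has two parts: an extrapolation theorem, based on the Rubio de Francia iteration algorithm, that reduces the problem to weighted $L^\infty$ spaces, and a linear selection theorem obtained by iterating convex-set valued functions.
\end{abstract}

\maketitle

\section{Introduction}

Our goal is to construct linear extension operators for Sobolev spaces of orders one and two, on arbitrary subsets of $\R^n$, when the exponent does not exceed the dimension. We begin with the history of the problem. For $m\ge1$ and $1<p<\infty$, let $L^{m,p}(\R^n)$ be the space of $F\in W^{m,p}_\loc(\R^n)$ with finite seminorm $\|\nabla^mF\|_p$. If $p>n/m$, these functions are continuous. Given any $E\subset\R^n$, we can then form the space $L^{m,p}(E)$ of their restrictions to $E$, with seminorm
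\[ \|f\|_{L^{m,p}(E)}=\inf\{\|\nabla^mF\|_p: F|_E=f\}. \]
An \emph{extension operator} is a map $T:L^{m,p}(E)\to L^{m,p}(\R^n)$ such that $Tf|_E=f$. The problem, which goes back to Whitney~\cite{Wh}, is whether there is one that is both bounded and linear.

When $p=2$, an orthogonal projection gives such an operator. For $C^{1,\omega}$ the corresponding problem was solved by Brudnyi and Shvartsman~\cite{BS}, and for $C^m$ by Fefferman~\cite{Fe}. For Sobolev spaces with $p>n$, the case $m=1$ is due to Shvartsman~\cite{Sh09}, and the case $m=n=2$ to Israel~\cite{Is} and Shvartsman~\cite{Sh14}. The general result is the following~\cite{FIL}.

\begin{theorem}[Fefferman, Israel and Luli]\label{thm:FIL}
If $n<p<\infty$, then for every $E\subset\R^n$ there is a linear extension operator $L^{m,p}(E)\to L^{m,p}(\R^n)$ with norm at most $C(m,n,p)$.
\end{theorem}

The hypothesis $p>n$ makes the derivatives of order $m-1$ continuous, and the proof depends on this. Much less is known when $n/m<p\le n$, even in the first case, $L^{2,p}(\R^2)$ with $1<p<2$. Special planar sets were treated by Drake, Fefferman, Ren and Skorobogatova~\cite{DFRS} and studied by Carruth and Israel~\cite{CI}. The latter related them to an extension problem on weighted trees, which Fefferman and Klartag~\cite{FK} had solved for radially symmetric binary trees and left open in general.

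When $m=1$ and $p\le n$, restrictions still make sense if we use the precise representative of $F$ and identify functions on $E$ that agree quasi-everywhere, that is, off a set of $p$-capacity zero. Here linear extension operators have been found for regular sets by Jonsson and Wallin~\cite{JW}, and for thick sets by Rychkov~\cite{Ry} and by Vodop'yanov and Tyulenev~\cite{VT}. For general compact sets Tyulenev~\cite{Ty} constructed one with a small loss in the exponent. We know of no earlier result in either order that covers all sets when $p\le n$, $p\ne2$, without a loss.

We can now state our main theorems.

\begin{theorem}\label{thm:second}
If $\max(1,n/2)<p<\infty$, then for every $E\subset\R^n$ there is a linear extension operator $L^{2,p}(E)\to L^{2,p}(\R^n)$ with norm at most $C(n,p)$.
\end{theorem}

\begin{theorem}\label{thm:first}
If $1<p<\infty$, then for every $E\subset\R^n$ there is a linear extension operator $L^{1,p}(E)\to L^{1,p}(\R^n)$ with norm at most $C(n,p)$. Here restrictions are taken quasi-everywhere.
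\end{theorem}

\begin{remark}
In the plane, Theorem~\ref{thm:second} covers all $1<p<\infty$. Both theorems also hold for the inhomogeneous spaces. In particular, $W^{1,p}_0(\Omega)$ is complemented in $W^{1,p}(\R^n)$ for every open set $\Omega$: see Corollary~\ref{cor:inhom}. The same method solves the problem for all finite weighted trees, with an absolute constant: see Theorem~\ref{thm:trees}.
\end{remark}

\begin{remark}
We do not settle the case $m\ge3$, $p\le n$, or the quasi-everywhere version of the case $m=2$, $p\le n/2$. Our extrapolation theorem holds in every order, but we can verify its hypothesis only in the cases stated. Also, our operators come from separation and compactness arguments, so we do not get the explicit structure obtained in~\cite{FIL} for $p>n$.
\end{remark}

The proof shares its use of extrapolation and John ellipsoids with the work of Bownik and Cruz-Uribe~\cite{BC} on matrix weights. They extended the Rubio de Francia extrapolation theorem~\cite{RdF} to that setting, including extrapolation from the endpoint $p_0=\infty$, which in the scalar case is due to Harboure, Mac\'\i as and Segovia~\cite{HMS}. Their central idea is to carry out the iteration on convex-set valued functions, for which the necessary operations are available, and to return to ellipsoids by John's theorem when linear algebra is required.

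We also start from $p_0=\infty$, but what we extrapolate is the existence of an operator. Suppose that for each $A_1$ weight $h$ there is a linear extension operator, depending on $h$, for the class of functions with $|\nabla^mF|\le h$. We show that there is then a single operator that is bounded on $L^{m,p}$. In the weighted problem, the averages of $\nabla^{m-1}F$ are Lipschitz for a metric on the dyadic cubes, and the data on $E$ locate each average up to a convex set. We regularize this convex-set valued function by iteration, pass to John ellipsoids once, at the end, and then correct the averages one semi-axis at a time.

Several other ideas have earlier sources. Shvartsman~\cite{Sh17} used $A_1$ weights to write $L^{1,p}$, $p>n$, as a union of Lipschitz spaces. The reduction of second order extension problems to Lipschitz selection, and linear selection theorems for families of affine subspaces, are due to Brudnyi and Shvartsman~\cite{BS}. The operator that we iterate is Shvartsman's balanced refinement~\cite{Sh21}, and its limit is a core in the sense of Fefferman and Shvartsman~\cite{FS}. Our averaging operators are related to the gentle partitions of unity of Lee and Naor~\cite{LN}. The separation argument is of the kind used in the factorization theorems of Maurey~\cite{Mau} and Rubio de Francia~\cite{RdF}.

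The paper is arranged as follows. Sections~\ref{sec:convex} and~\ref{sec:weights} contain preliminary results, on convex sets and on the metric defined by an $A_1$ weight. In Section~\ref{sec:selection} we iterate convex-set valued functions and prove the selection theorem. In Section~\ref{sec:extrapolation} we prove the extrapolation theorem, and in Section~\ref{sec:extension} we deduce Theorems~\ref{thm:second} and~\ref{thm:first}. Section~\ref{sec:applications} gives two applications.

We use the following notation. Scalars are real. Cubes have sides parallel to the axes, and $\D$ is the family of half-open dyadic cubes in $\R^n$. A cube $Q$ has center $x_Q$ and side length $\ell(Q)$, $tQ$ is its concentric dilate, and $\av{g}_Q$ is the average of $g$ on $Q$. For $Q\in\D$, $Q^{(k)}$ is its dyadic ancestor of side $2^k\ell(Q)$. Two cubes \emph{touch} if their closures meet. The closed unit ball of $\R^d$ is $\BB$, and $B_R$ is the ball of radius $R$ about $0$ in $\R^n$. We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Such constants never depend on $E$, and they depend on a weight only through the number $\kappa$ in Definition~\ref{def:weight}.

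\section{Convex sets and ellipsoids}\label{sec:convex}

In this section we record two consequences of John's theorem. Let $K\subset\R^d$ be compact, convex and symmetric. Applying that theorem in the span of $K$, we get an orthonormal basis $e_1,\dots,e_d$ and numbers $\lambda_1\ge\dots\ge\lambda_d\ge0$ such that
\begin{equation}\label{eq:john}
\mathcal E\subset K\subset\sqrt d\,\mathcal E,\qquad \mathcal E=\Big\{\sum_j t_j\lambda_je_j:\sum_j t_j^2\le1\Big\}.
\end{equation}
For $0\le k<d$, let $\Pi_k$ be the orthogonal projection onto the span of $e_{k+1},\dots,e_d$. For $1\le k\le d$, the Kolmogorov widths of $K$ are
\[ s_k(K)=\inf\{t\ge0: K\subset L+t\BB\text{ for some subspace $L$ with }\dim L<k\}. \]
They decrease with $k$, and it is clear that
\begin{equation}\label{eq:width}
K\subset K'+t\BB\quad\Longrightarrow\quad s_k(K)\le s_k(K')+t.
\end{equation}

\begin{lemma}\label{lem:john}
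With $s_k=s_k(K)$, the following hold:
\begin{enumerate}
\item[(a)] $\Pi_kK\subset\sqrt d\,s_{k+1}\BB$ for $0\le k<d$;
\item[(b)] $(I-\Pi_k)(K+s_k\BB)\subset2\sqrt d\,K$ for $1\le k<d$;
\item[(c)] $s_d\BB\subset\sqrt d\,K$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subspace of dimension less than $k$ is orthogonal to some unit vector $e$ in the span of $e_1,\dots,e_k$, and $\lambda_ke\in\mathcal E$. It follows that $s_k(\mathcal E)=\lambda_k$, so $\lambda_k\le s_k\le\sqrt d\,\lambda_k$. The lemma now follows from~\eqref{eq:john} and the inclusions $\Pi_k\mathcal E\subset\lambda_{k+1}\BB$, $(I-\Pi_k)\mathcal E\subset\mathcal E$, $(I-\Pi_k)\lambda_k\BB\subset\mathcal E$ and $\lambda_d\BB\subset\mathcal E$.
\end{proof}

\begin{lemma}\label{lem:HB}
Let $\Y$ be a subspace of a seminormed space $\Z$. Suppose $g:\Y\to\R^d$ is linear and $g(F)\in K$ whenever $\|F\|<1$. Then $g$ has a linear extension to $\Z$ such that $g(F)\in dK$ whenever $\|F\|\le1$.
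\end{lemma}

\begin{proof}
By~\eqref{eq:john}, $|g(F)\cdot e_j|\le\sqrt d\,\lambda_j\|F\|$ on $\Y$. Extend each of these functionals with the same bound by the Hahn--Banach theorem. If $\|F\|\le1$, then $g(F)=\sum t_j\lambda_je_j$ with $|t_j|\le\sqrt d$, so $g(F)\in d\,\mathcal E$.
\end{proof}

\section{$A_1$ weights and a metric on the dyadic cubes}\label{sec:weights}

In this section we attach a metric to a weight and construct averaging operators adapted to it.

\begin{definition}\label{def:weight}
Given $q,\kappa\ge1$, we write $h\in A_1(q,\kappa)$ if $h\in L^q_\loc(\R^n)$, $h$ is bounded below by a positive constant, and for every cube $Q$,
\[ \av{h^q}_Q^{1/q}\le\kappa\essinf_Qh. \]
\end{definition}

Fix such a weight for this section and the next. We have
\begin{equation}\label{eq:A1}
\av h_Q\le\kappa h\ \text{ a.e. on }Q,\qquad \av h_R\le\kappa\av h_Q\ \text{ if }Q\subset R.
\end{equation}
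Two touching cubes of comparable size lie in a third cube of comparable size, so by~\eqref{eq:A1} the averages of $h$ on them are comparable.

\subsection*{The metric}
Given distinct $Q,Q'\in\D$, write $Q\sim Q'$ if they touch and $\frac12\le\ell(Q)/\ell(Q')\le2$. This makes $\D$ a connected graph. Define
\[ \omega(Q)=\ell(Q)\av h_Q, \]
give the edge $Q\sim Q'$ the length $\omega(Q)+\omega(Q')$, and let $\delta$ be the resulting path metric. If $Q\sim Q'$, then $\omega(Q)\approx\omega(Q')\approx\delta(Q,Q')$. Hence a function $u$ on $\D$ has Lipschitz constant $\Lip(u)\lesssim1$ exactly when $|u(Q)-u(Q')|\lesssim\omega(Q)$ on every edge. In particular, by the Poincar\'e inequality,
\begin{equation}\label{eq:poincare}
|\nabla G|\le h\quad\Longrightarrow\quad \Lip\big(Q\mapsto\av G_Q\big)\lesssim1.
\end{equation}

For a fixed $Q\in\D$, let
\[ \omega_k=\omega(Q^{(k)}),\qquad t_k=\omega_0+\dots+\omega_k. \]
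By~\eqref{eq:A1} and the lower bound on $h$,
\begin{equation}\label{eq:tk}
t_{k+1}\lesssim t_k,\qquad t_k\lesssim2^k\omega_0,\qquad t_k\to\infty.
\end{equation}
The next lemma says that, up to a constant, the chain of ancestors is a shortest path.

\begin{lemma}\label{lem:ray}
If $S\in\D$ touches $Q^{(k)}$ and has the same size, then $\delta(Q,S)+\omega_0\approx t_k$.
\end{lemma}

\begin{proof}
The upper bound is given by the path $Q,Q^{(1)},\dots,Q^{(k)},S$. For the lower bound, let $J_t$ be the cube with center $x_Q$ and side $2t$, and define
\[ \phi(r)=\int_{\ell(Q)}^r\av h_{J_t}\,dt,\qquad r(Z)=\ell(Z)+|x_Z-x_Q|_\infty,\quad Z\in\D. \]
If $Z\sim Z'$, then $|r(Z)-r(Z')|\lesssim\ell(Z)$. For $t$ between $r(Z)$ and $r(Z')$, the cube $J_t$ contains $Z$ or $Z'$, so $\av h_{J_t}\lesssim\av h_Z$ by~\eqref{eq:A1}. Thus $\Lip(\phi\circ r)\lesssim1$. Since $\phi(r(Q))=0$ and $r(S)\ge2^k\ell(Q)$,
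\[ \delta(Q,S)\gtrsim\phi(2^k\ell(Q))=\sum_{j=1}^k\int_{2^{j-1}\ell(Q)}^{2^j\ell(Q)}\av h_{J_t}\,dt\approx\sum_{j=1}^k\omega_j. \qedhere \]
\end{proof}

\subsection*{Averaging operators}
Fix smooth functions $\eta_S\ge0$, $S\in\D$, which are translates and dilates of a single function, such that $\eta_S$ is supported in $\frac98S$, $\eta_S\gtrsim1$ on $S$, and $\sum_{\ell(S)=2^j}\eta_S=1$ for every $j$.

\begin{prop}\label{prop:average}
Given $s:\D\to[0,\infty)$ with $\Lip(s)\le1$, there exist finitely supported probability measures $\mu_Q$ on $\D$ such that:
\begin{enumerate}
\item[(a)] if $\mu_Q(S)\ne0$, then $\delta(Q,S)\le s(Q)$;
\item[(b)] if $Q\sim Q'$, then $(s(Q)+\omega(Q))\,\|\mu_Q-\mu_{Q'}\|_{\ell^1}\lesssim\omega(Q)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $b=b(n,\kappa)\ge2$ so that $t_{k+1}\le bt_k$ and, in Lemma~\ref{lem:ray},
\[ b^{-1}t_k\le\delta(Q,S)+\omega_0\le bt_k. \]
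Let $\epsilon=1/(12b^3)$. Let $\psi:\R\to[0,1]$ be a Lipschitz function that equals $1$ on $[2\epsilon,\frac12]$ and vanishes outside $(\epsilon,1)$.

Call $Q$ \emph{regular} if $s(Q)>b^2\epsilon^{-1}\omega(Q)$. If $Q$ is not regular, let $\mu_Q$ be the point mass at $Q$. If it is, let $\mu_Q=\nu_Q/\|\nu_Q\|_{\ell^1}$, where
\begin{equation}\label{eq:nu}
\nu_Q(S)=\omega(S)\,\eta_S(x_Q)\,\psi\big(\delta(Q,S)/s(Q)\big)\quad\text{if }\ell(S)\ge\ell(Q),
\end{equation}
and $\nu_Q(S)=0$ otherwise. Property (a) is clear.

We first estimate the mass of $\nu_Q$. Write $s=s(Q)$. If $\ell(S)=2^k\ell(Q)$, $k\ge0$, and $\eta_S(x_Q)\ne0$, then $S$ touches $Q^{(k)}$. So there are boundedly many such $S$ for each $k$, they satisfy $\omega(S)\approx\omega_k$, and Lemma~\ref{lem:ray} applies to them. If $\nu_Q(S)\ne0$, we get
\begin{equation}\label{eq:window}
\epsilon s/b\le t_k\le2bs.
\end{equation}
Hence the support of $\nu_Q$ is finite. Since $\epsilon s/b>b\omega_0\ge t_1$, we also have $k\ge2$ on it.

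On the other hand, if $s/(4b^2)\le t_k\le s/(2b)$, then $2\epsilon s\le\delta(Q,S)\le s/2$, so the factor $\psi$ in~\eqref{eq:nu} equals $1$. We have $t_0<s/(4b^2)$, and the last $t_k$ that does not exceed $s/(2b)$ is larger than $s/(2b^2)$. The sum of the $\omega_k$ over these $k$ is therefore at least $s/(4b^2)$. Together with~\eqref{eq:window}, this gives $\|\nu_Q\|_{\ell^1}\approx s$.

Now let $Q\sim Q'$. Then $|s(Q)-s(Q')|\lesssim\omega_0$. If one of the two cubes is not regular, then $s\lesssim\omega_0$ and (b) is trivial. If both are regular, then $s(Q')\approx s$, and it will suffice to prove that
\begin{equation}\label{eq:nudiff}
\|\nu_Q-\nu_{Q'}\|_{\ell^1}\lesssim\omega_0.
\end{equation}
By symmetry we need only sum over the support of $\nu_Q$. There $\ell(S)=2^k\ell(Q)>\ell(Q')$, so $\nu_{Q'}(S)$ is also given by the product in~\eqref{eq:nu}. Moreover, since $\delta(Q,S)\le s$,
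\[ |\eta_S(x_Q)-\eta_S(x_{Q'})|\lesssim2^{-k},\qquad \Big|\frac{\delta(Q,S)}{s(Q)}-\frac{\delta(Q',S)}{s(Q')}\Big|\lesssim\frac{\omega_0}s. \]
By~\eqref{eq:tk} and~\eqref{eq:window}, $2^{-k}\lesssim\omega_0/t_k\lesssim\omega_0/s$. Hence $|\nu_Q(S)-\nu_{Q'}(S)|\lesssim\omega_k\omega_0/s$. The $\omega_k$ with $t_k\le2bs$ add up to at most $2bs$, and~\eqref{eq:nudiff} follows.
\end{proof}

\section{Convex-set valued functions}\label{sec:selection}

In this section we prove the selection theorem. A \emph{seminorm function} $\rho$ assigns to each $Q\in\D$ a seminorm $\rho_Q$ on $\R^d$. Its unit balls
\[ \sigma(Q)=\{\xi\in\R^d:\rho_Q(\xi)\le1\} \]
form a function with values in the closed, convex, symmetric sets. A \emph{selection} of $\sigma$ is a function $u$ with $u(Q)\in\sigma(Q)$ for all $Q$.

\subsection*{The iteration algorithm for convex sets}
We assume no regularity of $\sigma$, and instead produce some by iteration. Define
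\[ \Nn\sigma(Q)=\bigcap_{S\in\D}\big(\sigma(S)+\delta(Q,S)\BB\big),\qquad K(Q)=\bigcap_{k\ge0}\Nn^k\sigma(Q). \]
Taking $S=Q$, we see that the iterates decrease. They are closed, convex and symmetric. They need not be ellipsoids even if the $\sigma(Q)$ are, and replacing them by John ellipsoids could cost a factor of $\sqrt d$ at every step.

\begin{lemma}\label{lem:iteration}
The function $K$ has the following properties:
\begin{enumerate}
\item[(a)] $K(Q)\subset\sigma(Q)$;
\item[(b)] every selection $u$ of $\sigma$ with $\Lip(u)\le1$ is a selection of $K$;
\item[(c)] $K(Q)\subset K(S)+\delta(Q,S)\BB$ for all $Q,S\in\D$;
\item[(d)] if no nonzero vector is annihilated by every $\rho_Q$, then each $K(Q)$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. A selection of $\sigma$ with $\Lip(u)\le1$ is a selection of $\Nn\sigma$, so (b) follows by induction. If $\xi\in K(Q)$, the sets $\Nn^k\sigma(S)\cap(\xi+\delta(Q,S)\BB)$ are nonempty, compact and decreasing. They have a common point, and this proves (c). By (a) and (c), each $\rho_S$ is bounded on $K(Q)$. Under the hypothesis of (d), a finite sum of the $\rho_S$ is a norm, so $K(Q)$ is bounded.
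\end{proof}

\subsection*{Linear selections}
In our applications, $\Y$ below will consist of functions that vanish on $E$. A linear map that vanishes on $\Y$ then depends only on the data on $E$.

\begin{theorem}\label{thm:selection}
Let $\rho$ be a seminorm function, and let $\Y$ be a subspace of a seminormed space $\Z$. Let $F\mapsto u_F$ be a linear map from $\Z$ to the $\R^d$-valued functions on $\D$ such that
\[ \Lip(u_F)\le\|F\|\ \ (F\in\Z),\qquad \rho_Q(u_F(Q))\le\|F\|\ \ (F\in\Y,\ Q\in\D). \]
Then there is a linear map $F\mapsto v_F$ that vanishes on $\Y$ and satisfies
\[ \Lip(v_F)\le C\|F\|,\qquad \rho_Q\big(u_F(Q)-v_F(Q)\big)\le C\|F\| \]
for all $F\in\Z$ and $Q\in\D$. The constant $C$ depends only on $n$, $d$ and $\kappa$.
\end{theorem}

\begin{proof}
Projecting $u_F$ onto the orthogonal complement of the common kernel of the $\rho_Q$, we may assume that this kernel is trivial. Then the sets $K(Q)$ are compact. Let $s_k(Q)$ and $\Pi_k(Q)$ be their widths and projections, as in Section~\ref{sec:convex}. By~\eqref{eq:width} and Lemma~\ref{lem:iteration}(c), $\Lip(s_k)\le1$.

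If $F\in\Y$ and $\|F\|<1$, then $u_F(Q)\in K(Q)$ by Lemma~\ref{lem:iteration}(b). For each $Q$, use Lemma~\ref{lem:HB} to extend the map $F\mapsto u_F(Q)$ from $\Y$ to a linear map $F\mapsto g_F(Q)$ on $\Z$. Then $a_F=u_F-g_F$ is linear in $F$ and vanishes for $F\in\Y$.

Let $\mu^k_Q$ be the measures given by Proposition~\ref{prop:average} for $s=s_k$. Set $v^0_F=0$, and for $0\le k<d$ define
\begin{equation}\label{eq:scheme}
c^k_F(S)=\Pi_k(S)\big(a_F(S)-v^k_F(S)\big),\qquad v^{k+1}_F(Q)=v^k_F(Q)+\sum_S\mu^{k+1}_Q(S)\,c^k_F(S).
\end{equation}
Each $v^k_F$ is linear in $F$ and vanishes for $F\in\Y$. By homogeneity we may fix $F$ with $\|F\|\le1$, and we drop it from the notation. We will show by induction that for $1\le k\le d$,
\begin{equation}\label{eq:induction}
\Lip(v^k)\lesssim1,\qquad u(Q)-v^k(Q)\in C\big(K(Q)+s_k(Q)\BB\big).
\end{equation}
By Lemmas~\ref{lem:john}(c) and~\ref{lem:iteration}(a), $v=v^d$ then has the required properties.

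Fix $0\le k<d$, and assume~\eqref{eq:induction} if $k\ge1$. Let $e=u-v^k$, so that $\Lip(e)\lesssim1$. Write $\Pi_Q=\Pi_k(Q)$ and $s=s_{k+1}$, and split
\[ e(Q)=\xi+\zeta,\qquad \xi=(I-\Pi_Q)e(Q),\quad \zeta=\Pi_Qe(Q). \]
Then $\xi\in CK(Q)$: if $k=0$ we have $\xi=0$, and otherwise this follows from~\eqref{eq:induction} and Lemma~\ref{lem:john}(b). We claim that for every $S\in\D$,
\begin{equation}\label{eq:claim}
|c^k(S)-\zeta|\lesssim r,\qquad\text{where } r=s(Q)+\delta(Q,S).
\end{equation}
Note that $s(S)\le r$. Since $a-v^k=e-g$,
\[ c^k(S)-\zeta=-\Pi_Sg(S)+\Pi_S\big(e(S)-e(Q)\big)+\Pi_S\xi-(I-\Pi_S)\zeta. \]
The first term is $O(r)$ by Lemma~\ref{lem:john}(a), because $g(S)\in dK(S)$. The second is $O(r)$ because $e$ is Lipschitz. The third is $O(r)$ because $\xi\in CK(Q)\subset C(K(S)+r\BB)$.

The fourth term is zero if $k=0$. If $k\ge1$, then $|\zeta|\lesssim s_k(Q)\le s_k(S)+r$ by~\eqref{eq:induction} and Lemma~\ref{lem:john}(a). By Lemmas~\ref{lem:john}(b) and~\ref{lem:iteration}(c),
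\[ s_k(S)(I-\Pi_S)\BB\subset CK(S)\subset C\big(K(Q)+r\BB\big). \]
Applying $\Pi_Q$ and Lemma~\ref{lem:john}(a), we get $s_k(S)\|\Pi_Q(I-\Pi_S)\|\lesssim r$. The operator $(I-\Pi_S)\Pi_Q$ is the transpose of $\Pi_Q(I-\Pi_S)$ and has norm at most $1$. Therefore
\[ |(I-\Pi_S)\zeta|=|(I-\Pi_S)\Pi_Q\zeta|\lesssim\big(s_k(S)+r\big)\|\Pi_Q(I-\Pi_S)\|\lesssim r. \]
This proves~\eqref{eq:claim}.

Let $w=v^{k+1}-v^k$. By~\eqref{eq:claim} and Proposition~\ref{prop:average}(a), $|w(Q)-\zeta|\lesssim s(Q)$. Hence
\[ u(Q)-v^{k+1}(Q)=\xi+(\zeta-w(Q))\in C\big(K(Q)+s_{k+1}(Q)\BB\big). \]
If $Q'\sim Q$, then $\delta(Q,S)\lesssim s(Q)+\omega(Q)$ on the supports of both $\mu^{k+1}_Q$ and $\mu^{k+1}_{Q'}$. These are probability measures, so by~\eqref{eq:claim} and Proposition~\ref{prop:average}(b),
\[ |w(Q)-w(Q')|=\Big|\sum_S\big(\mu^{k+1}_Q(S)-\mu^{k+1}_{Q'}(S)\big)\big(c^k(S)-\zeta\big)\Big|\lesssim\omega(Q). \]
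Thus $\Lip(v^{k+1})\lesssim1$, and the induction is complete.
\end{proof}

\section{Extrapolation of extension operators}\label{sec:extrapolation}

In this section $m\ge1$ is arbitrary and $1\le q<p<\infty$. It is convenient to forget the set $E$ and keep only the space of functions that vanish on it.

\begin{definition}
Let $Y$ be a closed subspace of $W^{m,p}_\loc(\R^n)$, and let $\F$ be a subspace of $L^{m,p}(\R^n)$. A map $T:\F\to W^{m,p}_\loc(\R^n)$ is a \emph{$Y$-operator} if it is linear, $F-TF\in Y$ for all $F\in\F$, and $TF=0$ for all $F\in\F\cap Y$.
\end{definition}

Given a weight $h$, let $\|F\|_h=\big\||\nabla^mF|/h\big\|_\infty$. Let $M$ be the uncentered maximal operator over cubes, let $\|M\|$ be its norm on $L^{p/q}(\R^n)$, and set $\kappa=(2\|M\|)^{1/q}$.

\begin{theorem}\label{thm:extrapolation}
Let $Y$ be a closed subspace of $W^{m,p}_\loc(\R^n)$. Suppose there is a constant $A$ with the following property. For every $h\in A_1(q,\kappa)\cap L^p_\loc$, and every finite dimensional $\F\subset L^{m,p}(\R^n)$ on which $\|\cdot\|_h$ is finite, there is a $Y$-operator $T$ on $\F$ such that
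\begin{equation}\label{eq:hyp}
\|TF\|_h\le A\|F\|_h,\qquad F\in\F.
\end{equation}
Then there is a $Y$-operator $T$ on $L^{m,p}(\R^n)$ such that
\[ \|\nabla^mTF\|_p\le C(m,n)A\,\|\nabla^mF\|_p. \]
\end{theorem}

The proof uses two lemmas. The first is the classical iteration algorithm.

\begin{lemma}\label{lem:RdF}
Given a nonnegative $g\in L^p(\R^n)$ and $R,\epsilon>0$, there exists $h\in A_1(q,\kappa)\cap L^p_\loc$ such that $h\ge g$ and $\|h\|_{L^p(B_R)}\le2\|g\|_p+\epsilon$.
\end{lemma}

\begin{proof}
Let $H=\sum_{k\ge0}(2\|M\|)^{-k}M^k(g^q)$. Then $H\ge g^q$, $\|H\|_{p/q}\le2\|g\|_p^q$, and $MH\le2\|M\|H$. Take $h=(H+t)^{1/q}$ with $t>0$ small.
\end{proof}

\begin{lemma}\label{lem:separation}
Let $\Phi_1,\dots,\Phi_N$ be nonnegative convex functions on a nonempty convex set $\mathcal T$, and let $a_1,\dots,a_N\ge0$. Suppose that for all $\lambda_1,\dots,\lambda_N>0$,
\[ \inf_{T\in\mathcal T}\sum_i\lambda_i\Phi_i(T)\le\sum_i\lambda_ia_i. \]
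Then for every $\epsilon>0$ there exists $T\in\mathcal T$ such that $\Phi_i(T)<a_i+\epsilon$ for all $i$.
\end{lemma}

\begin{proof}
Suppose not. Then the convex set of $z\in\R^N$ that dominate some $(\Phi_i(T))_i$ is disjoint from the open convex set $\{z: z_i<a_i+\epsilon\text{ for all }i\}$. Separating them, we get $\lambda_i\ge0$ with $\sum\lambda_i=1$ such that $\sum\lambda_i\Phi_i(T)\ge\sum\lambda_ia_i+\epsilon$ for all $T$. Since $\Phi_i\ge0$, increasing each $\lambda_i$ slightly contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extrapolation}]
Let $N_0$ be the number of multi-indices of length $m$, and set $A_0=2N_0A$. We first treat finitely many functions at a time, and then pass to a limit.

Fix $F_1,\dots,F_N\in L^{m,p}(\R^n)$ and $R\ge1$, and let $\F$ be the span of the $F_i$. The $Y$-operators on $\F$ form a convex set. Given $\lambda_i>0$ and $\epsilon>0$, apply Lemma~\ref{lem:RdF} to
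\[ g=\Big(\sum_i\lambda_i|\nabla^mF_i|^p\Big)^{1/p}, \]
and let $T$ satisfy~\eqref{eq:hyp} for the resulting weight $h$. If $\sum|c_i|^{p'}\le1$, then $F=\sum c_i\lambda_i^{1/p}F_i$ satisfies $\|F\|_h\le1$ by H\"older's inequality. Since $T$ is linear, for $|\alpha|=m$ we have
\[ \Big|\sum_ic_i\lambda_i^{1/p}\,\partial^\alpha TF_i\Big|\le Ah\quad\text{a.e.} \]
Take the supremum over a countable dense set of such $(c_i)$, and sum over $\alpha$. This gives
\[ \Big(\sum_i\lambda_i|\nabla^mTF_i|^p\Big)^{1/p}\le N_0Ah\quad\text{a.e.} \]
Integrating over $B_R$ and letting $\epsilon\to0$, we see that Lemma~\ref{lem:separation} applies with $\Phi_i(T)=\|\nabla^mTF_i\|^p_{L^p(B_R)}$ and $a_i=A_0^p\|\nabla^mF_i\|_p^p$. So for each index $\iota=(\{F_1,\dots,F_N\},R)$ there is a $Y$-operator $T_\iota$ on $\F$ such that
\begin{equation}\label{eq:finite}
\|\nabla^mT_\iota F_i\|^p_{L^p(B_R)}\le A_0^p\|\nabla^mF_i\|_p^p+1/R,\qquad 1\le i\le N.
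\end{equation}

Let $\mathcal P$ be the polynomials of degree less than $m$, with the norm of $L^2(B_1)$. Let $\pi$ be the orthogonal projection onto $Y\cap\mathcal P$; it is defined and continuous on $W^{m,p}_\loc$. Replacing $T_\iota$ by $(I-\pi)T_\iota$, we may assume that $\pi T_\iota=0$.

Direct the indices by inclusion of the finite sets and by increasing $R$, and fix an ultrafilter that contains all tails. Fix $F\in L^{m,p}(\R^n)$. By~\eqref{eq:finite} and the Poincar\'e inequality, $T_\iota F=P_\iota+G_\iota$, where $P_\iota\in\mathcal P$ and $G_\iota$ is eventually bounded in each space $W^{m,p}(B_r)$. Suppose $\|P_\iota\|\to\infty$ along the ultrafilter. Then $(T_\iota F-F)/\|P_\iota\|$ converges in $W^{m,p}_\loc$ to some $P\in\mathcal P$ of norm $1$. We have $P\in Y$ because $Y$ is closed, and $\pi P=0$, which is impossible.

Therefore $T_\iota F$ is bounded along the ultrafilter in each of the reflexive spaces $W^{m,p}(B_r)$, and so has a weak limit $TF$ in $W^{m,p}_\loc$. The map $T$ is linear and vanishes on $Y\cap L^{m,p}$. Closed subspaces are weakly closed, so $F-TF\in Y$. Finally, \eqref{eq:finite} and weak lower semicontinuity give $\|\nabla^mTF\|_p\le A_0\|\nabla^mF\|_p$.
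\end{proof}

\section{Extension of Sobolev functions}\label{sec:extension}

In this section we prove the two main theorems. In both, $Y$ is the space of functions in $W^{m,p}_\loc(\R^n)$ that vanish on $E$. If $T$ is a $Y$-operator on $L^{m,p}(\R^n)$, then $TF$ agrees with $F$ on $E$ and depends only on $F|_E$. Thus it will suffice to check that $Y$ is closed and to construct operators satisfying~\eqref{eq:hyp}.

\subsection*{The second order case}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Let $q$ be the midpoint of $\max(1,n/2)$ and $p$. Point evaluations are continuous on $W^{2,p}_\loc$, so $Y$ is closed. We may assume that $E$ is closed, and the theorem is trivial if $E=\emptyset$ or $E=\R^n$. Fix $h$ and $\F$ as in Theorem~\ref{thm:extrapolation}.

For $F\in\F$ and $Q\in\D$, define
\[ u_F(Q)=\av{\nabla F}_Q,\qquad \rho_Q(\xi)=\sup_{x,y\in E\cap\overline{17Q}}\frac{|\xi\cdot(x-y)|}{\ell(Q)\,\omega(Q)}, \]
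where the supremum over an empty set is $0$. By~\eqref{eq:poincare}, $\Lip(u_F)\lesssim\|F\|_h$. Since $q>n/2$, the Sobolev and Poincar\'e inequalities and Definition~\ref{def:weight} give, for $x,y\in\overline{17Q}$,
\begin{equation}\label{eq:morrey}
|F(x)-F(y)-u_F(Q)\cdot(x-y)|\lesssim\ell(Q)^2\av{|\nabla^2F|^q}_{17Q}^{1/q}\lesssim\ell(Q)\,\omega(Q)\|F\|_h.
\end{equation}
In particular, $\rho_Q(u_F(Q))\lesssim\|F\|_h$ if $F\in\F\cap Y$. Apply Theorem~\ref{thm:selection} with $\Z=\F$, $\Y=\F\cap Y$, and a constant multiple of the seminorm $\|\cdot\|_h$. By its conclusion and~\eqref{eq:morrey}, the resulting map $F\mapsto v_F$ satisfies $\Lip(v_F)\lesssim\|F\|_h$ and
\begin{equation}\label{eq:jets}
|F(x)-F(y)-v_F(Q)\cdot(x-y)|\lesssim\ell(Q)\,\omega(Q)\|F\|_h,\qquad x,y\in E\cap\overline{17Q}.
\end{equation}

We now carry out a truncated Whitney construction, measuring distances in the $\ell^\infty$ norm. For $j\ge0$, let $\W_j$ be the family of maximal dyadic cubes $Q$ for which $\ell(Q)\le2^{-j}$ or $\dist(Q,E)\ge\ell(Q)$. These cubes partition $\R^n$ and have side at least $2^{-j}$. If $Q\in\W_j$, then $\dist(Q^{(1)},E)<2\ell(Q)$. So we can choose $y_Q\in E$, independently of $j$, at distance less than $4\ell(Q)$ from every point of $\overline Q$. It follows that no cube of $\W_j$ that touches $Q$ can have side $4\ell(Q)$ or more. Hence distinct touching cubes $Q,Q'\in\W_j$ satisfy $Q\sim Q'$, and $y_Q,y_{Q'}\in\overline{17Q}$.

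Define
\[ P_Q(x)=F(y_Q)+v_F(Q)\cdot(x-y_Q),\qquad \theta_Q=\frac{\eta_Q}{\sum_{S\in\W_j}\eta_S},\qquad G_j=\sum_{Q\in\W_j}\theta_QP_Q. \]
Suppose $\|F\|_h\le1$. If $Q,Q'\in\W_j$ touch, then
\[ |\nabla P_Q-\nabla P_{Q'}|\lesssim\omega(Q),\qquad |P_Q(y_{Q'})-P_{Q'}(y_{Q'})|\lesssim\ell(Q)\,\omega(Q), \]
by the Lipschitz bound and by~\eqref{eq:jets}, respectively. So $|P_Q-P_{Q'}|\lesssim\ell(Q)\omega(Q)$ on $Q$. On $Q$ we have $G_j=P_Q+\sum\theta_{Q'}(P_{Q'}-P_Q)$, where only the cubes touching $Q$ contribute. By the product rule and~\eqref{eq:A1},
\begin{equation}\label{eq:Gj}
|\nabla^2G_j|\lesssim\omega(Q)/\ell(Q)=\av h_Q\lesssim h\quad\text{a.e. on }Q.
\end{equation}
If $x\in E\cap Q$, then $\ell(Q)=2^{-j}$, and by~\eqref{eq:jets},
\[ |G_j(x)-F(x)|\lesssim\ell(Q)^2\av h_Q\le2^{-j(2-n/q)}\|h\|_{L^q(Q)}\to0\quad\text{as }j\to\infty. \]
Near any point outside $E$, $G_j$ is independent of $j$ for $j$ large. Thus $G_j$ converges everywhere to a function $TF$ that equals $F$ on $E$.

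By~\eqref{eq:Gj} and the Poincar\'e inequality, the sequence $G_j$ is bounded in $W^{2,p}_\loc$, so the convergence is locally uniform and also weak in that space. Hence $TF\in W^{2,p}_\loc$ and $|\nabla^2TF|\lesssim h$. The map $T$ is linear. If $F\in\F\cap Y$, then $v_F=0$ and $F(y_Q)=0$, so $TF=0$. This proves~\eqref{eq:hyp} with $A=C(n,p)$.
\end{proof}

\subsection*{The first order case}
Let $F^*(x)$ be the limit of the averages of $F$ over $B(x,r)$ as $r\to0$, when it exists. We need the following facts about $p$-capacity; see~\cite[Chapters~2 and~6]{AH}.
\begin{enumerate}
\item[(i)] If $F\in W^{1,p}_\loc$, then $F^*$ exists quasi-everywhere. If $F_j\to F$ in $W^{1,p}_\loc$, then a subsequence of $F_j^*$ converges to $F^*$ quasi-everywhere.
\item[(ii)] If $0\le g\in L^p_\loc$, then $\int_0^1\av g_{B(x,r)}\,dr<\infty$ for quasi-every $x$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
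Now $Y$ consists of the $F$ with $F^*=0$ quasi-everywhere on $E$, and it is closed by (i). Take $q=1$, and fix $h$ and $\F$ as in Theorem~\ref{thm:extrapolation}. For $x\in Q\in\D$, let
\[ \tau_Q(x)=\sum_{S\in\D,\ x\in S\subset Q}\omega(S). \]
By (ii), these sums are finite for quasi-every $x$, and then $\tau_Q(x)\to0$ as $Q$ shrinks to $x$. At such a point, if $\|G\|_h<\infty$, the Poincar\'e inequality shows that $G^*(x)$ exists and
\begin{equation}\label{eq:tail}
|G^*(x)-\av G_Q|\lesssim\tau_Q(x)\|G\|_h.
\end{equation}
Let $E'$ be the set of $x\in E$ at which the sums are finite and $F^*(x)=0$ for all $F\in\F\cap Y$. Since $\F$ is finite dimensional, $E\setminus E'$ has capacity zero.

Take $d=1$ and define
\[ u_F(Q)=\av F_Q,\qquad \rho_Q(\xi)=\sup_{x\in E'\cap Q}\frac{|\xi|}{\tau_Q(x)}. \]
This is finite because $\tau_Q\ge\omega(Q)$. By~\eqref{eq:poincare} and~\eqref{eq:tail}, Theorem~\ref{thm:selection} applies as before. We get a linear map $F\mapsto v_F$, vanishing on $\F\cap Y$, such that if $\|F\|_h\le1$,
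\begin{equation}\label{eq:values}
\Lip(v_F)\lesssim1,\qquad |\av F_Q-v_F(Q)|\lesssim\tau_Q(x)\quad\text{for }x\in E'\cap Q.
\end{equation}

Let $G_j=\sum_{\ell(S)=2^{-j}}v_F(S)\eta_S$. On a dyadic cube $Q$ of side $2^{-j}$, we have
\[ |G_j-v_F(Q)|\lesssim\omega(Q),\qquad |\nabla G_j|\lesssim\av h_Q\lesssim h,\qquad |G_{j+1}-G_j|\lesssim\omega(Q)\lesssim2^{-j}h. \]
So $G_j$ converges in $L^p_\loc$ to a function $TF$ with $|\nabla TF|\lesssim h$ and $|TF-G_j|\lesssim2^{-j}h$. In particular, $|\av{TF}_Q-v_F(Q)|\lesssim\omega(Q)$ for every $Q$. Let $Q$ shrink to a point $x\in E'$. Then~\eqref{eq:tail} and~\eqref{eq:values} give $(TF)^*(x)=F^*(x)$. Thus $T$ is a $Y$-operator that satisfies~\eqref{eq:hyp} with $A=C(n,p)$.
\end{proof}

\section{Two applications}\label{sec:applications}

We first pass to the inhomogeneous spaces.

\begin{corollary}\label{cor:inhom}
Let $m=2$ and $\max(1,n/2)<p<\infty$, or let $m=1$ and $1<p<\infty$. For every $E\subset\R^n$, the functions in $W^{m,p}(\R^n)$ that vanish on $E$ (quasi-everywhere if $m=1$) form the kernel of a linear projection of norm at most $C(n,p)$.
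\end{corollary}

\begin{proof}
For each unit dyadic cube $S$, let $T_S$ be the $Y$-operator constructed above for the set $E\cup(\R^n\setminus2S)$. Define $TF=\sum_ST_S(\eta_SF)$. The term indexed by $S$ vanishes almost everywhere outside $2S$. So by the Poincar\'e inequality its $W^{m,p}$ norm is at most $C\|\nabla^m(\eta_SF)\|_p$. The cubes $2S$ have bounded overlap, so $T$ is bounded. Finally, $TF=F$ on $E$, and $TF=0$ if $F=0$ on $E$. Hence $T^2=T$ and $T$ has the stated kernel.
\end{proof}

If $\Omega$ is open, then $W^{1,p}_0(\Omega)$ consists exactly of the functions in $W^{1,p}(\R^n)$ that vanish quasi-everywhere off $\Omega$~\cite[Theorem~9.1.3]{AH}. It is therefore complemented, with a constant independent of $\Omega$.

Our second application is to the problem of Fefferman and Klartag~\cite{FK}. Consider a finite tree with vertex set $V$ and positive edge weights $w_e$. For $F:V\to\R$, let $\nabla_eF$ be the difference of $F$ along the (arbitrarily oriented) edge $e$, and set $\|F\|^p=\sum_ew_e|\nabla_eF|^p$.

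\begin{theorem}\label{thm:trees}
There is an absolute constant $C_0$ such that for every finite weighted tree, every nonempty $E\subset V$, and every $1<p<\infty$, there is a linear extension operator $T:\R^E\to\R^V$ with $\|T(F|_E)\|\le C_0\|F\|$ for all $F\in\R^V$.
\end{theorem}

\begin{proof}
Matou\v sek~\cite{Mat} proved that a Lipschitz map from a subset of a metric tree into a Banach space extends to the whole tree, with its Lipschitz constant multiplied by at most an absolute constant $C_0$. Give the edges arbitrary lengths $h_e>0$. Apply this theorem to the canonical isometry of $E$ into the dual of the space of Lipschitz functions on $E$ vanishing at a base point. We get a linear extension operator $T_h$ such that if $|\nabla_eF|\le h_e$ for all $e$, then $|\nabla_eT_h(F|_E)|\le C_0h_e$ for all $e$.

Given $F_1,\dots,F_N$ and $\lambda_i>0$, take $h_e=(\sum_i\lambda_i|\nabla_eF_i|^p)^{1/p}+\epsilon$. As in the proof of Theorem~\ref{thm:extrapolation},
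\[ \sum_i\lambda_i|\nabla_eT_h(F_i|_E)|^p\le C_0^ph_e^p. \]
Multiply by $w_e$, sum over $e$, and let $\epsilon\to0$. Lemma~\ref{lem:separation} then gives a linear extension operator $T_N$ with
\[ \|T_N(F_i|_E)\|^p\le C_0^p\|F_i\|^p+1/N,\qquad 1\le i\le N. \]
Let $(F_i)$ be a dense sequence in $\R^V$ that begins with a basis. Then the $T_N$ are bounded in a finite dimensional space, and any limit point is the desired operator.
\end{proof}

\end{document}
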